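\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\gl}{\mathfrak{gl}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fr}{Fr}

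\title[Ax--Schanuel with analytic coefficients]{The Ax--Schanuel theorem with arbitrary analytic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Ax--Schanuel theorem for variations of Hodge structures survives when algebraic equations are replaced by equations built from arbitrary holomorphic functions of $m$ variables, provided the intersection has rank greater than $m$ in each simple factor of the period domain. This condition is sharp, and the case $m=0$ is the theorem of Bakker and Tsimerman. The functions need not satisfy any differential equation or admit any analytic continuation. The proof rests on a commutator bound for derivations that obey the chain rule.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{History}

Ax's theorem \cite{Ax} says that an algebraic variety meets the graph of the exponential map in the expected dimension unless an algebraic subgroup accounts for the excess. Its analogue was proved for the $j$-function by Pila and Tsimerman \cite{PT}, for Shimura varieties by Mok, Pila and Tsimerman \cite{MPT}, and for all pure period maps by Bakker and Tsimerman \cite{BT}. The last of these is the basis of the geometric Zilber--Pink theorem of Baldi, Klingler and Ullmo \cite{BKU}. It has since been extended to mixed variations \cite{Chiu,GK} and to period matrices \cite{BT2}, and Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN} found a differential proof that applies to a large class of flat connections.

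In these theorems the transcendental map becomes more general, while the variety that meets its graph stays algebraic. Another function may enter the equations if it comes with a flat connection of its own, as the exponential does in \cite[Theorem E]{BCFN}. Some results of Ax--Lindemann type do allow non-algebraic varieties, but they use global hypotheses on them; see for instance \cite{UY}.

Here we prove that the dimension bound holds against equations of a completely arbitrary analytic nature. All that matters is the number of variables of the functions from which they are built. This measure of complexity goes back to Hilbert's thirteenth problem \cite{Vit}. The classical way to separate a given function from all functions of fewer variables, due to Ostrowski \cite{Ost}, is to show that it satisfies no algebraic differential equation. That method says nothing about periods, which satisfy the Picard--Fuchs equations.

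\subsection{Statement of Results}

\begin{defn}\label{class}
For integers $m,q\geq0$, let $\sA(m,q)$ be the smallest collection of holomorphic germs $(\C^N,a)\to\C$, with $N$ and $a$ arbitrary, that has the following properties.
\begin{enumerate}[label=(A\arabic*)]
\item It contains all polynomials, and all holomorphic germs with $N\leq m$.
\item It is closed under composition.
\item It contains the solution $y(x)$ of $F(x,y)=0$ whenever it contains $F$ and $\partial F/\partial y\neq0$ at the base point.
\item It contains germs $y_1,\dots,y_k$ with $k\leq q$ whenever $\partial y_l/\partial x_i=F_{li}(x,y(x))$ for all $l,i$, with $F_{li}$ in the collection.
\end{enumerate}
A locally closed analytic subset $V$ of a smooth algebraic variety has \emph{type $(m,q)$} if near each of its points, in algebraic local coordinates, it is the zero set of finitely many germs in $\sA(m,q)$.
\end{defn}

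Repeated use of (A3) gives the implicit function theorem for systems, so the choice of coordinates is irrelevant. Algebraic subvarieties have type $(0,0)$. Equations of type $(1,0)$ may involve any number of functions such as $\exp$, $\Gamma$, $\zeta$, Painlev\'e transcendents or lacunary series, nested to any depth and combined with algebraic functions of any number of variables. Taking $q=1$ adds primitives of closed forms and leaves of codimension one foliations.

Let $X$ be a smooth irreducible complex algebraic variety carrying a polarized integral variation of Hodge structures $\sH$. After passing to a finite cover, we assume that the monodromy group is torsion-free and that its Zariski closure $\G$ is connected. The Lie algebra $\g$ of $\G$ is semisimple. Let $D\subset\check D$ be the period domain attached to $\G$ and its compact dual, and let $D=\prod_jD_j$ be the decomposition given by the $\Q$-simple ideals of $\g$. We write $W\subset X\times D$ for the graph of the multivalued period map.

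For a closed irreducible subvariety $Z\subset X$, let $\G_Z$ be the identity component of the Zariski closure of the monodromy of its smooth locus. We call $Z$ \emph{weakly special} if it is maximal with this group. These are the weak Mumford--Tate subvarieties of \cite{BT}; see \cite{KO}. \emph{Special} subvarieties are defined in the same way using the generic Mumford--Tate group. Finally, for a semisimple Lie algebra $\s$, let $c(\s)$ be the least codimension of a proper subalgebra of $\s_\C$.

\begin{thm}[Ax--Schanuel with analytic coefficients]\label{main}
Let $V\subset X\times\check D$ have type $(m,q)$ with $q<c(\g)$. Let $U$ be an irreducible component of $V\cap W$ with
\[\codim U<\codim V+\codim W,\]
all codimensions being taken in $X\times\check D$. If $m>0$, assume that each projection $U\to D_j$ has generic rank greater than $m$. Then the image of $U$ in $X$ lies in a proper weakly special subvariety.
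\end{thm}

The case $m=q=0$ is \cite[Theorem 1.1]{BT}. The rank condition cannot be relaxed, because every submanifold of $W$ of dimension at most $m$ has type $(m,0)$ and may be taken as $V$.

The bound on $q$ is sharp as well. For the moduli space of abelian varieties we have $c(\mathfrak{sp}_{2g})=2g-1$. The line spanned by a flat section solves a first order system in $2g-1$ unknowns, and $2g+1$ such lines determine the period point. So $W$ itself has type $(0,2g-1)$.

In this example the theorem reads as follows. Let $\pi:\HH_g\to\mathcal A_g$ be the uniformization of a fine moduli space of principally polarized abelian varieties with level structure.

\begin{cor}\label{siegel}
Let $A\subset\HH_g$ and $B\subset\mathcal A_g$ have type $(m,2g-2)$. Every irreducible component of $A\cap\pi^{-1}(B)$ of dimension greater than
\[\max(m,\ \dim A+\dim B-\dim\mathcal A_g)\]
maps into a proper special subvariety. In particular, if $A$ is irreducible and $\dim A>m$, then $\pi(A)$ is Zariski dense or lies in a proper special subvariety.
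\end{cor}

For instance, take any two germs of holomorphic curves of symmetric matrices whose sum $\tau_1(s)+\tau_2(t)$ is an immersed surface in $\HH_g$. If a nonzero Siegel modular form vanishes on this surface, then the surface maps into a proper special subvariety.

The exceptional subvarieties in Theorem \ref{main} are finite in number over compact families.

\begin{cor}\label{finite}
Suppose that $\g$ is $\Q$-simple, that $q<c(\g)$, and that $W\to D$ has discrete fibers. Let $\mathcal V\subset X\times D\times\C^k$ be a locally closed analytic set whose fibers $V_s$ over $\C^k$ have type $(m,q)$ and dimension at most $d$, and let $C\subset\mathcal V$ be compact. Consider the irreducible components $U$ of the sets $V_s\cap W$ such that $U\times\{s\}$ meets $C$ and $\dim U>\max(m,d-\dim D)$. Their images in $X$ lie in finitely many proper special subvarieties.
\end{cor}

We also prove an inequality for full period matrices, which applies to mixed variations and treats the simple factors separately. Let $\sH$ be an admissible graded-polarizable integral variation of mixed Hodge structures of rank $r$ on $X$. Let $\Fr\to X$ be the frame bundle of the associated algebraic flat bundle, and let $U$ be a connected complex submanifold of a horizontal leaf of $\Fr$. Write $Z$ for the Zariski closure of the image of $U$ in $X$, and $\g_Z$ for the Lie algebra of $\G_Z$.

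The monodromy Lie algebra of $\gr\sH$ on $Z$ is semisimple, and we identify it with a Levi subalgebra of $\g_Z$. By \cite{Andre} it is normalized by the generic Mumford--Tate group. Each of its $\Q$-simple ideals $\s$ therefore defines a subvariation of $\End(\gr\sH)$ on a finite cover of the smooth locus of $Z$, with period map $\phi_\s:z\mapsto F^0_z\s_\C$. Call $\s$ \emph{visible} if $c(\s)>q$ and if either $m=0$ or $\phi_\s$ has generic rank greater than $m$ on $U$. Let $\p\subset\g_{Z,\C}$ be the ideal generated by the visible factors.

\begin{thm}\label{frames}
If $V\subset\Fr$ has type $(m,q)$ and contains $U$, then $\dim V\geq\dim U+\dim\p$.
\end{thm}

If $\g_Z$ is perfect and all factors are visible, then $\p=\g_{Z,\C}$, and the bound is as strong as the one for algebraic $V$. This happens, for example, for the universal abelian variety when $\G_Z$ is as large as possible, $q\leq 2g-2$, and $U$ has rank greater than $m$ in $\mathcal A_g$. In general some part of $\g_Z$ must be discarded, since the logarithm is a function of one variable. We do not determine the contribution of $\g_{Z,\C}/\p$. We also stress that the results are functional, and give no new cases of the Zilber--Pink conjecture for points.

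\subsection{Outline of the proof}\label{outline}

Point counting is of no use here, since $V$ is only a germ. We work instead with the field $K$ of meromorphic germs at a point of $U$ lying over the smooth locus of $Z$. In an algebraic trivialization of the flat bundle, $U$ is given by a map $x$ to $X$ and a fundamental matrix $P\in\GL_r(K)$ of a system with algebraic connection matrix $\omega$. If $d$ denotes the K\"ahler differential of $K$ over $\C$, then
\begin{equation}\label{theta}
\theta=P^{-1}(dP-\omega P)\in\gl_r\otimes\Omega_{K/\C}
\end{equation}
vanishes on the usual partial derivatives, but not on all derivations of $K$. The heart of the paper is the following existence statement.

\begin{thm}\label{derivations}
Let $f_1,\dots,f_k\in\sA(m,q)$, and for each $i$ let $u_i$ be a tuple of holomorphic germs in $K$ such that $f_i(u_i)$ is defined. For every $A\in\p\otimes K$ there is a $\C$-derivation $\delta$ of $K$ such that $\theta(\delta)=A$ and
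\[\delta\bigl(f_i(u_i)\bigr)=\sum_l(\partial_lf_i)(u_i)\,\delta(u_{il})\qquad(i=1,\dots,k).\]
\end{thm}

Such derivations give tangent vectors to $V$, and the dimension bounds follow. For a single function of $m$ variables, $\delta$ comes from the monodromy along the fibers of an algebraic map (\S\ref{monodromy}). Treating the functions one after another in this way would cost $m$ dimensions each time. We avoid the loss in \S\ref{conormal} by showing that if $A_1$ is attained subject to one function and $A_2$ subject to another, then $[A_1,A_2]$ is attained subject to both. A perfect Lie algebra thus survives any number of conditions. In \S\ref{type} we translate Definition \ref{class} into this language, and the proofs are completed in \S\ref{proof}.

The use of horizontal K\"ahler differentials is due to Ax \cite{Ax}. The use of the form $\theta$, and the argument of \S\ref{monodromy} when $m=0$, come from \cite{BCFN}. Derivations that respect a family of holomorphic functions were studied by Wilkie \cite{Wilkie} and by Jones, Kirby and Servi \cite{JKS}. The commutator argument is modelled on the familiar fact that a nonabelian simple quotient of a subdirect product of groups is a quotient of one factor. The parameter $q$ is the easier of the two to handle; for a related result on the $j$-function see \cite{Freitag}.

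\section{Conormal forms}\label{conormal}

Let $K$ be the field of meromorphic germs at $0\in\C^n$, and let $T$ be the $K$-span of the partial derivatives. Put $\Omega=\Omega_{K/\C}$, so that $\C$-derivations of $K$ are the same as $K$-linear functionals on $\Omega$. Let $N\subset\Omega$ be the annihilator of $T$. For $\xi\in T$ and $\nu\in N$ set $\nabla_\xi\nu=\iota_\xi d\nu$. Since $\nu(\xi)=0$, we have
\[\nabla_\xi(a\nu)=\xi(a)\nu+a\nabla_\xi\nu\qquad(a\in K).\]

\subsection{Integrable subspaces}

A $K$-subspace $S\subset N$ is \emph{integrable} if $dS\subset S\wedge\Omega$. This can be checked on a spanning set, so sums of integrable subspaces are integrable. If $S$ is integrable, then it is stable under every $\nabla_\xi$, and $d\sigma(\delta,\delta')=0$ whenever $\sigma\in S$ and the derivations $\delta,\delta'$ both annihilate $S$.

We will use the following standard fact twice.

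\begin{lemma}\label{support}
Let $F$ be a set of derivations of $K$ with field of constants $M$. Every $K$-subspace of a direct sum of copies of $K$ that is stable under the coordinatewise action of $F$ is spanned by vectors with coordinates in $M$.
\end{lemma}

\begin{proof}
The subspace is spanned by its nonzero vectors $v$ of minimal support, and we may scale each to have a coordinate equal to $1$. For $\eta\in F$ the vector $\eta v$ then has smaller support, so it is zero.
\end{proof}

Fix $\theta\in\gl_r\otimes N$ with $d\theta=-\theta\wedge\theta$. In other words,
\begin{equation}\label{MC}
d\theta(\delta,\delta')=-[\theta(\delta),\theta(\delta')]
\end{equation}
for all derivations $\delta,\delta'$. In particular $\nabla_\xi\theta=0$ for $\xi\in T$. For an integrable subspace $S$, let $\h(S)\subset\gl_r$ be the annihilator of $\{\alpha\in\gl_r^*\mid\alpha(\theta)\in S\}$. It decreases as $S$ increases.

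\begin{lemma}\label{values}
We have $\{\theta(\delta)\mid\delta(S)=0\}=\h(S)\otimes K$, and $\h(S)$ is a Lie subalgebra. If $S\subset S'$ are integrable, then $\dim\h(S)/\h(S')\leq\dim_KS'/S$.
\end{lemma}

\begin{proof}
Consider the map $\gl_r^*\otimes K\to\Omega/S$ given by $\theta$. Since $\nabla\theta=0$ and $S$ is stable, its kernel is stable under the coordinatewise action of $T$. By Lemma \ref{support} the kernel is defined over $\C$. Dualizing gives the first assertion. It also shows that $\dim\h(S)$ is the rank of this map, which gives the last one.

If $A,A'\in\h(S)$, write them as $\theta(\delta),\theta(\delta')$ with $\delta,\delta'$ annihilating $S$. By \eqref{MC}, $\alpha([A,A'])=0$ whenever $\alpha(\theta)\in S$.
\end{proof}

\subsection{Saturated subfields}

For a subfield $\C\subset M\subset K$, let $F_M\subset T$ be the subspace annihilating $M$. The \emph{rank} of $M$ is the codimension of $F_M$ in $T$. We call $M$ \emph{saturated} if it is the whole field of constants of $F_M$. The field of constants of any subset of $T$ is saturated, and a saturated field is algebraically closed in $K$. Put
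\[N_M=N\cap K\,dM,\qquad N_M^0=N\cap M\,dM,\]
where $K\,dM$ and $M\,dM$ denote the spans of $dM$ over $K$ and over $M$. For $\nu\in N^0_M$ the form $d\nu$ is a sum of terms $da\wedge db$ with $a,b\in M$. Hence
\begin{equation}\label{basic}
\iota_\delta d\nu=0\qquad\text{if }\nu\in N_M^0\text{ and }\delta(M)=0.
\end{equation}

\begin{lemma}\label{saturated}
Let $M$ be saturated.
\begin{enumerate}
\item The space $N_M$ is integrable and is spanned over $K$ by $N_M^0$.
\item If a derivation $\delta$ annihilates $N_M$, then $\delta-\xi$ annihilates $M$ for some $\xi\in T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be the rank of $M$. Choose $u_1,\dots,u_s\in M$ and $\xi_1,\dots,\xi_s\in T$ such that $(\xi_au_b)$ is the identity matrix. By dimension, $F_M$ is the annihilator in $T$ of $u_1,\dots,u_s$. It therefore contains $[\xi_a,\xi_b]$, and also $[\eta,\xi_a]$ for $\eta\in F_M$. The second fact and saturation give $\xi_aM\subset M$. So for $f\in M$,
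\[\nu(f):=df-\sum_a\xi_a(f)\,du_a\in N_M^0.\]
Any element of $K\,dM$ is a linear combination of the $\nu(f)$ and the $du_a$. If it lies in $N$, evaluating on $\xi_a$ shows that the coefficient of $du_a$ is zero. Thus the $\nu(f)$ span $N_M$. Since $\xi_a\xi_bf=\xi_b\xi_af$, we have
\[d\nu(f)=-\sum_a\nu(\xi_af)\wedge du_a,\]
which proves (1). For (2), take $\xi=\sum_a\delta(u_a)\xi_a$.
\end{proof}

\begin{lemma}\label{descent}
Let $S$ be integrable and let $M$ be saturated.
\begin{enumerate}
\item If $\nu\in S+N_M$ and $\nabla\nu=0$, then $\nu\in S+N_M^0$.
\item A $\nabla$-stable subspace $S'$ with $S\subset S'\subset S+N_M$ is spanned by $S$ and $S'\cap N_M^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis of $(S+N_M)/S$ represented by elements of $N^0_M$. By \eqref{basic}, for $\eta\in F_M$ the operator $\nabla_\eta$ acts in this basis by applying $\eta$ to the coordinates. In (1) the coordinates of $\nu$ are thus constants of $F_M$, and lie in $M$. Part (2) follows from Lemma \ref{support}.
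\end{proof}

\subsection{The commutator bound}

The next result makes no assumption on the relative position of the two fields, or on the algebraic relations between their elements.

\begin{prop}\label{commutator}
Let $S$ be integrable, let $M_1,M_2$ be saturated, and put $S_i=S+N_{M_i}$. Then
\[[\h(S_1),\h(S_2)]\subset\h(S_1+S_2).\]
\end{prop}

\begin{proof}
Let $A_i\in\h(S_i)$, and let $\alpha\in\gl_r^*$ be such that $\nu:=\alpha(\theta)\in S_1+S_2$. We must show that $\alpha([A_1,A_2])=0$.

By Lemma \ref{values} there is a derivation $\delta_i$ annihilating $S_i$ with $\theta(\delta_i)=A_i$. Subtracting an element of $T$ does not change its values on $N$, so by Lemma \ref{saturated}(2) we may assume that $\delta_i(M_i)=0$. By \eqref{MC} it is enough to show that $d\nu(\delta_1,\delta_2)=0$.

We have $\nabla\nu=0$ and $S_1+S_2=S_2+N_{M_1}=S_1+N_{M_2}$. Two applications of Lemma \ref{descent}(1) give $\nu_i\in N^0_{M_i}$ with
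\[\nu-\nu_1\in S_2,\qquad\nu-\nu_2\in S_1.\]
Then $\nu-\nu_1-\nu_2$ lies in $S_1\cap S_2$. This space is $\nabla$-stable and lies between $S$ and $S+N_{M_1}$. By Lemma \ref{descent}(2),
\[\nu=\nu_1+\nu_2+\sigma+\sum_ka_k\rho_k\]
with $\sigma\in S$, $a_k\in K$ and $\rho_k\in N^0_{M_1}\cap S_2$. Hence
\[d\nu=d\nu_1+d\nu_2+d\sigma+\sum_ka_k\,d\rho_k+\sum_kda_k\wedge\rho_k.\]
Evaluate this on $(\delta_1,\delta_2)$. The terms $d\nu_1$ and $d\rho_k$ vanish by \eqref{basic} applied to $\delta_1$, and $d\nu_2$ vanishes by \eqref{basic} applied to $\delta_2$. The term $d\sigma$ vanishes because both derivations annihilate $S$. The last sum vanishes because both annihilate $\rho_k\in S_1\cap S_2$.
\end{proof}

\begin{defn}
An \emph{$(m,q)$-system} is a subspace $S\subset N$ admitting a chain of integrable subspaces $S_0\subset S_1\subset\dots\subset S_k=S$ such that $\dim_KS_i/S_{i-1}\leq q$ for $i\geq 1$, and $S_0=N_{M_1}+\dots+N_{M_e}$ for saturated fields $M_1,\dots,M_e$ of rank at most $m$.
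\end{defn}

The zero subspace $N_\C$ is an $(m,q)$-system. So is the sum of two $(m,q)$-systems $S$ and $S'$, by means of the chain
\[S_0+S_0'\subset\dots\subset S+S_0'\subset\dots\subset S+S'.\]

\begin{prop}\label{survive}
Let $\s\subset\gl_r$ be a semisimple subalgebra with $c(\s)>q$. Suppose that $\s\subset\h(N_M)$ for every saturated field $M$ of rank at most $m$. Then $\s\subset\h(S)$ for every $(m,q)$-system $S$.
\end{prop}

\begin{proof}
We first show that $\s\subset\h(N_{M_1}+\dots+N_{M_e})$ by induction on $e$. The case $e=1$ is the hypothesis. For $e\geq2$ put $R=N_{M_3}+\dots+N_{M_e}$. By induction and Proposition \ref{commutator},
\[\s=[\s,\s]\subset[\h(R+N_{M_1}),\h(R+N_{M_2})]\subset\h(R+N_{M_1}+N_{M_2}).\]
Thus $\s\subset\h(S_0)$. If $\s\subset\h(S_{i-1})$, then by Lemma \ref{values} the intersection $\s\cap\h(S_i)$ is a subalgebra of codimension at most $q$ in $\s$, and so equals $\s$.
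\end{proof}

\section{Functions of type \texorpdfstring{$(m,q)$}{(m,q)}}\label{type}

The germs in $\sA(m,q)$ at a given point form a ring, by (A1) and (A2). By (A3) this ring contains the reciprocal of each element that is nonzero at the point. It is also closed under partial derivatives. Indeed, by the chain rule, the germs in $\sA(m,q)$ whose first partial derivatives lie in $\sA(m,q)$ form a collection satisfying (A1)--(A4).

For a holomorphic germ $f$ at $a\in\C^N$ and a holomorphic germ $u:(\C^n,0)\to(\C^N,a)$, put
\[\nu_f(u)=d\bigl(f(u)\bigr)-\sum_i(\partial_if)(u)\,du_i\in N.\]
A derivation obeys the chain rule for $f(u)$ exactly when it annihilates $\nu_f(u)$.

\begin{lemma}\label{chain}
If $f\in\sA(m,q)$, then $\nu_f(u)$ lies in an $(m,q)$-system for every $u$.
\end{lemma}

\begin{proof}
We check that the germs with this property satisfy (A1)--(A4).

If $f$ is a polynomial, then $\nu_f(u)=0$. If $f$ has at most $m$ variables, let $M$ be the field of constants of $\{\xi\in T\mid\xi u=0\}$. It is saturated of rank at most $m$, and it contains $f(u)$ and the $u_i$. So $\nu_f(u)\in N_M$.

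For (A2), use the identity
\begin{equation}\label{compose}
\nu_{f\circ g}(u)=\nu_f(g(u))+\sum_l(\partial_lf)(g(u))\,\nu_{g_l}(u).
\end{equation}
For (A3), apply it to $F(x,y(x))=0$. This shows that $\nu_y(u)$ is a multiple of $\nu_F(u,y(u))$.

For (A4), let $S$ be an $(m,q)$-system containing all the forms $\nu_{F_{li}}(u,y(u))$, and put
\[S'=S+\sum_{l=1}^kK\nu_{y_l}(u).\]
Since $\partial_iy_l=F_{li}(x,y(x))$, identity \eqref{compose} gives $\nu_{\partial_iy_l}(u)\in S'$. By the symmetry of second derivatives,
\[d\nu_{y_l}(u)=-\sum_id\bigl((\partial_iy_l)(u)\bigr)\wedge du_i=-\sum_i\nu_{\partial_iy_l}(u)\wedge du_i\in S'\wedge\Omega.\]
So $S'$ is integrable. As $k\leq q$, it is an $(m,q)$-system.
\end{proof}

A holomorphic germ $u:(\C^n,0)\to Y$ into a smooth variety is in particular a $K$-point of $Y$, and a derivation $\delta$ of $K$ gives a tangent vector $\delta u$ at that point.

\begin{lemma}\label{tangent}
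Suppose that $u$ has image in a set $V\subset Y$ of type $(m,q)$, and write $u$ in algebraic local coordinates. There are $f_1,\dots,f_c\in\sA(m,q)$ such that the vectors $\delta u$, for $\delta$ annihilating $\nu_{f_1}(u),\dots,\nu_{f_c}(u)$, form a $K$-vector space of dimension at most $\dim V$.
\end{lemma}

\begin{proof}
Put $d=\dim Y$. Let $R$ be the ring of germs in $\sA(m,q)$ at $u(0)$, and let $I\subset R$ be the ideal of those $f$ with $f(u)=0$. Choose $f_1,\dots,f_c\in I$ whose gradients along $u$ form a basis of the subspace of $K^d$ spanned by the gradients of all elements of $I$. If $\delta$ annihilates the $\nu_{f_i}(u)$, then $\delta u$ is annihilated by these $c$ gradients. So it suffices to show that $d-c\leq\dim V$.

Choose a $c\times c$ minor $\Delta$ of the Jacobian matrix of $f_1,\dots,f_c$ with $\Delta(u)\neq0$ in $K$. Cramer's rule gives $d-c$ vector fields $\zeta_k$ with coefficients in $R$ that annihilate the $f_i$ and are independent where $\Delta\neq0$. They span the tangent spaces of the manifold
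\[V'=\{f_1=\dots=f_c=0,\ \Delta\neq0\},\]
which has dimension $d-c$. For $f\in I$, the gradient of $f$ along $u$ is a linear combination of those of the $f_i$. Hence $\zeta_kf\in I$.

The local equations of $V$ lie in $I$, so all their iterated derivatives along the $\zeta_k$ vanish on the image of $u$. Fix representatives of all these germs, with $u$ defined on a connected neighborhood of $0$, and choose a point $p$ there with $\Delta(u(p))\neq0$. The equations of $V$ vanish to infinite order on $V'$ at $u(p)$. Thus $V'\subset V$ near $u(p)$.
\end{proof}

\section{Monodromy}\label{monodromy}

We return to the setting of Theorem \ref{frames}, with $K$, $x$, $P$ and $\theta$ as in \S\ref{outline} and $n=\dim U$. The form $\theta$ has entries in $N$ because $P$ is horizontal. It satisfies $d\theta=-\theta\wedge\theta$ because $d\omega=\omega\wedge\omega$. Since $U$ is connected, the germ $x$ has Zariski dense image in $Z$, so $\C(Z)\subset K$. We use the flat frame $P$ to regard $\G_Z(\C)$ as a subgroup of $\GL_r(\C)$.

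\begin{prop}\label{onefield}
For every saturated field $M\subset K$ of rank at most $m$, we have $\p\subset\h(N_M)$.
\end{prop}

\begin{proof}
Put $\h=\h(N_M)$. For $\alpha$ in a basis of the annihilator of $\h$, write
\[\alpha(\theta)=\sum_ia_i\,df_i,\qquad a_i\in K,\ f_i\in M.\]
Let $K_0\subset K$ be generated by $\C(Z)$, the entries of $P$, and all the $a_i$ and $f_i$. These identities hold already in $\Omega_{K_0/\C}$, which injects into $\Omega$. Let $M_0$ be the algebraic closure in $K_0$ of the field generated over $\C$ by the $f_i$. Then $M_0\subset M$.

Choose a model $b:Y\to B$ of the extension $K_0/M_0$ with $Y$ and $B$ smooth and affine. After shrinking $Y$, we may assume that $x$ is a dominant morphism from $Y$ to the smooth locus of $Z$, and that $\omega$, $P^{\pm1}$, the $a_i$ and the $f_i$ are regular on $Y$. The generic fiber of $b$ is geometrically irreducible. After shrinking $B$, we may therefore assume that $b$ is smooth and is a topological fiber bundle with connected fibers \cite[Corollaire 5.1]{Verdier}. By construction, the restriction of $\theta$ to any fiber takes values in $\h$.

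The inclusion $K_0\subset K$ defines a holomorphic map $y$ to $Y$ on the complement of a proper analytic subset in a small neighborhood of the base point of $U$. The coordinates of $b\circ y$ lie in $M$, so $b\circ y$ has rank at most $m$. Fix a point $p$ where $y$ is defined, and let $F$ be the fiber of $b$ through $y(p)$. Let $\Gamma_F\subset\Gamma_Y\subset\GL_r(\C)$ be the monodromy groups of $F$ and $Y$ at $y(p)$ in the frame $P$, and let $\fl$ be the Lie algebra of the Zariski closure of $\Gamma_F$.

\emph{Step 1: $[\fl,\fl]\subset\h$.} Let $Q$ be the multivalued horizontal matrix on $Y$ that agrees with $P$ at $y(p)$. Then $g=Q^{-1}P$ satisfies $g^{-1}dg=\theta$. Along any path in $F$ starting at $y(p)$, it therefore stays in the connected analytic subgroup $H\subset\GL_r(\C)$ with Lie algebra $\h$. After a loop with monodromy $\gamma$ it takes the value $\gamma^{-1}$. Hence $\Gamma_F\subset H$, and $\fl$ lies in the algebraic hull $\mathfrak a$ of $\h$. By Chevalley's theorem \cite[Corollary 7.9]{Borel}, $[\mathfrak a,\mathfrak a]=[\h,\h]\subset\h$.

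\emph{Step 2: $\fl$ is an ideal of $\g_{Z,\C}$ defined over $\Q$.} Since $x$ is dominant, $\Gamma_Y$ has finite index in the monodromy group of the smooth locus of $Z$. Since $b$ is a fiber bundle, $\Gamma_F$ is normal in $\Gamma_Y$. Finally, $\Gamma_F$ preserves the integral structure.

\emph{Step 3: $\fl$ contains every visible factor $\s$.} If $m=0$, then $M=\C$ and $F=Y$, so $\fl=\g_{Z,\C}$. Let $m>0$, and suppose that $\fl$ projects to zero in $\s_\C$. A finite index subgroup of $\Gamma_F$ then acts trivially on $\s\subset\End(\gr\sH)$. By the theorem of the fixed part \cite[Theorem 7.22]{Schmid}, $\phi_\s$ is locally constant along $F$. The same holds on the nearby fibers, which have the same monodromy. As $b$ is smooth, $\phi_\s$ factors through $b$ near $y(p)$. It follows that $\phi_\s$ has rank at most $m$ on a neighborhood of $p$ in $U$, contrary to visibility.

Since $\s$ is $\Q$-simple, Step 2 now shows that the image of $\fl$ in the semisimple quotient of $\g_{Z,\C}$ contains $\s_\C$. The image of $\s_\C$ in $\g_{Z,\C}/\fl$ is then both solvable and perfect, hence zero.

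By Steps 2 and 3, $[\fl,\fl]$ is an ideal of $\g_{Z,\C}$ containing each visible $\s=[\s,\s]$. So it contains $\p$, and Step 1 finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{derivations}]
By Lemma \ref{chain} there is an $(m,q)$-system $S$ containing all the $\nu_{f_i}(u_i)$. Let $\s'$ be a $\G_Z(\C)$-conjugate of $\s_\C$ for a visible factor $\s$. Then $\s'\subset\p$ and $c(\s')>q$, so Propositions \ref{onefield} and \ref{survive} give $\s'\subset\h(S)$. The span of all such $\s'$ is invariant under $\G_Z(\C)$, so it is an ideal, and it equals $\p$. Thus $\p\subset\h(S)$, and Lemma \ref{values} provides $\delta$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{proof}

We begin with period matrices, where the count is simplest.

\begin{proof}[Proof of Theorem \ref{frames}]
Apply Lemma \ref{tangent} to the germ $u=(x,P)$ of $U$ in $\Fr$. Let $\mathcal D$ be the space of derivations annihilating the resulting forms $\nu_{f_i}(u)$, and put $E=\{\delta u\mid\delta\in\mathcal D\}$. Then $\dim_KE\leq\dim V$.

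By \eqref{theta}, $\theta(\delta)$ is a linear function of $\delta u$, so we have a linear map $E\to\gl_r\otimes K$. Its image contains $\p\otimes K$ by Theorem \ref{derivations}. Its kernel contains the vectors $\xi u$ for $\xi\in T\subset\mathcal D$, and these form a space of dimension $n$ because $u$ is an immersion. Hence $\dim_KE\geq n+\dim\p$.
\end{proof}

Now let $\sH$ be pure. For a $\Q$-simple ideal $\s\subset\g_Z$, write $d(\s)=\dim\s_\C/F^0\s_\C$. This is the dimension of the corresponding factor of the period domain of $Z$.

\begin{prop}\label{inequality}
Let $V\subset X\times\check D$ have type $(m,q)$, and let $U\subset V\cap W$ be an irreducible locally closed analytic set. Let $Z$ be the Zariski closure of the image of $U$ in $X$. Then
\[\dim V\geq\dim U+\sum_{\s\ \mathrm{visible}}d(\s).\]
\end{prop}

\begin{proof}
We may replace $U$ by a small neighborhood of a smooth point lying over the smooth locus of $Z$. The sheet of $W$ through this point is given by a flat trivialization, which lifts $U$ to a leaf of $\Fr$. In the notation of \S\ref{outline}, the germ of $U$ is then $u=(x,\tau)$ with
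\[\tau=P^{-1}\cdot\Phi(x),\]
where $\Phi$ is the Hodge filtration, viewed as a map to the flag variety of $\C^r$ by means of the algebraic trivialization. The map $\Phi$ is algebraic \cite[Theorem 4.13]{Schmid}. So for every derivation $\delta$ of $K$ we have
\[\delta\tau=\kappa(\delta x)-\theta(\delta)\cdot\tau,\qquad\text{where}\quad\kappa(v)=P^{-1}\bigl(d\Phi(v)-\omega(v)\cdot\Phi(x)\bigr).\]
Here $A\cdot\tau$ denotes the tangent vector at $\tau$ induced by $A\in\gl_r\otimes K$.

Define $\mathcal D$ and $E$ as in the previous proof, now for $u=(x,\tau)$. Then $\dim_KE\leq\dim V$. The linear map $(v,w)\mapsto\kappa(v)-w$ sends $\delta u\in E$ to $\theta(\delta)\cdot\tau$. Its kernel on $E$ contains the vectors $\xi u$ with $\xi\in T$, which form a space of dimension $\dim U$. By Theorem \ref{derivations} its image contains $(\p\otimes K)\cdot\tau$.

Since $\sH$ is pure, $\p$ is the direct sum of the complexified visible factors. Its stabilizer at each point $\tau(p)$ is $F^0_p\p$. Hence $(\p\otimes K)\cdot\tau$ has dimension $\sum d(\s)$, and the inequality follows.
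\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the image of $U$ lies in no proper weakly special subvariety. Then its Zariski closure $Z$ has $\G_Z=\G$. The maps $\phi_\s$ are the projections to the $D_j$, and $c(\s)\geq c(\g)>q$, so every factor is visible. Proposition \ref{inequality} gives $\dim V\geq\dim U+\dim\check D$. Since $W$ has codimension $\dim\check D$, this says that $\codim U\geq\codim V+\codim W$, a contradiction.
\end{proof}

For the corollaries we need one more observation.

\begin{lemma}\label{special}
Suppose that $\g$ is $\Q$-simple. A proper weakly special subvariety $Z$ on which the period map is nonconstant lies in a proper special subvariety.
\end{lemma}

\begin{proof}
We have $\G_Z\neq\G$, and $\G_Z\neq1$ by the theorem of the fixed part. So $\G_Z$ is not normal in $\G$. By \cite{Andre}, $\G_Z$ is normal in the generic Mumford--Tate group of $Z$, while that of $X$ contains $\G$. These two Mumford--Tate groups must therefore differ.
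\end{proof}

\begin{proof}[Proof of Corollary \ref{siegel}]
For the first assertion, apply Theorem \ref{main} to $V=B\times A$ and use Lemma \ref{special}. For the second, take $B$ to be the Zariski closure of $\pi(A)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Put $e=\max(m,d-\dim D)$. Let $\Sigma$ be the set of points of $\mathcal V\cap(W\times\C^k)$ at which the fiber over $\C^k$ has local dimension greater than $e$. By the Cartan--Remmert theorem, $\Sigma$ is a closed analytic subset of $\mathcal V$. It is the union of the sets $U\times\{s\}$, where $U$ is a component of $V_s\cap W$ of dimension greater than $e$.

Theorem \ref{main} and Lemma \ref{special} apply to each such $U$. So $\Sigma$ maps into the union of the proper special subvarieties of $X$, which are algebraic and countable in number \cite{CDK}. By Baire's theorem each irreducible component of $\Sigma$ maps into one of them. Only finitely many components meet $C$.
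\end{proof}

\begin{thebibliography}{BCFN21}

\bibitem[And92]{Andre}
Y.~Andr\'e.
\newblock Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part.
\newblock {\em Compositio Math.}, 82:1--24, 1992.

\bibitem[Ax71]{Ax}
J.~Ax.
\newblock On Schanuel's conjectures.
\newblock {\em Ann. of Math. (2)}, 93:252--268, 1971.

\bibitem[BCFN21]{BCFN}
D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, and J.~Nagloo.
\newblock A differential approach to Ax--Schanuel, I.
\newblock arXiv:2102.03384, 2021.

\bibitem[BKU24]{BKU}
G.~Baldi, B.~Klingler, and E.~Ullmo.
\newblock On the distribution of the Hodge locus.
\newblock {\em Invent. Math.}, 235:441--487, 2024.

\bibitem[Bor91]{Borel}
A.~Borel.
\newblock {\em Linear algebraic groups}, second edition.
\newblock Graduate Texts in Mathematics 126. Springer, 1991.

\bibitem[BT19]{BT}
B.~Bakker and J.~Tsimerman.
\newblock The Ax--Schanuel conjecture for variations of Hodge structures.
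\newblock {\em Invent. Math.}, 217:77--94, 2019.

\bibitem[BT22]{BT2}
B.~Bakker and J.~Tsimerman.
\newblock Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture.
\newblock arXiv:2208.05182, 2022.

\bibitem[CDK95]{CDK}
E.~Cattani, P.~Deligne, and A.~Kaplan.
\newblock On the locus of Hodge classes.
\newblock {\em J. Amer. Math. Soc.}, 8:483--506, 1995.

\bibitem[Chi21]{Chiu}
K.~C.~T. Chiu.
\newblock Ax--Schanuel for variations of mixed Hodge structures.
\newblock arXiv:2101.10968, 2021.

\bibitem[Fre21]{Freitag}
J.~Freitag.
\newblock Not Pfaffian.
\newblock arXiv:2109.09230, 2021.

\bibitem[GK24]{GK}
Z.~Gao and B.~Klingler.
\newblock The Ax--Schanuel conjecture for variations of mixed Hodge structures.
\newblock {\em Math. Ann.}, 388:3847--3895, 2024.

\bibitem[JKS16]{JKS}
G.~Jones, J.~Kirby, and T.~Servi.
\newblock Local interdefinability of Weierstrass elliptic functions.
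\newblock {\em J. Inst. Math. Jussieu}, 15:673--691, 2016.

\bibitem[KO21]{KO}
B.~Klingler and A.~Otwinowska.
\newblock On the closure of the Hodge locus of positive period dimension.
\newblock {\em Invent. Math.}, 225:857--883, 2021.

\bibitem[MPT19]{MPT}
N.~Mok, J.~Pila, and J.~Tsimerman.
\newblock Ax--Schanuel for Shimura varieties.
\newblock {\em Ann. of Math. (2)}, 189:945--978, 2019.

\bibitem[Ost20]{Ost}
A.~Ostrowski.
\newblock \"Uber Dirichletsche Reihen und algebraische Differentialgleichungen.
\newblock {\em Math. Z.}, 8:241--298, 1920.

\bibitem[PT16]{PT}
J.~Pila and J.~Tsimerman.
\newblock Ax--Schanuel for the $j$-function.
\newblock {\em Duke Math. J.}, 165:2587--2605, 2016.

\bibitem[Sch73]{Schmid}
W.~Schmid.
\newblock Variation of Hodge structure: the singularities of the period mapping.
\newblock {\em Invent. Math.}, 22:211--319, 1973.

\bibitem[UY18]{UY}
E.~Ullmo and A.~Yafaev.
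\newblock Holomorphic curves in compact Shimura varieties.
\newblock {\em Ann. Inst. Fourier}, 68:647--659, 2018.

\bibitem[Ver76]{Verdier}
J.-L. Verdier.
\newblock Stratifications de Whitney et th\'eor\`eme de Bertini--Sard.
\newblock {\em Invent. Math.}, 36:295--312, 1976.

\bibitem[Vit04]{Vit}
A.~G. Vitushkin.
\newblock On Hilbert's thirteenth problem and related questions.
\newblock {\em Russian Math. Surveys}, 59:11--25, 2004.

\bibitem[Wil08]{Wilkie}
A.~J. Wilkie.
\newblock Some local definability theory for holomorphic functions.
\newblock In {\em Model theory with applications to algebra and analysis, Vol.~1}, pages 197--213. Cambridge University Press, 2008.

\end{thebibliography}

\end{document}
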